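\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\A{\mathbb{A}}\def\F{\mathbb{F}}\def\T{\mathbb{T}}
\def\m{\mathfrak{m}}\def\g{\mathfrak{g}}\def\E{\mathcal{E}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{fct}[thm]{Fact}
\numberwithin{equation}{section}

\begin{document}

\begin{center}\large\sc Rigid inner twists and the $p$-adic Jacquet--Langlands correspondence\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be a semisimple group over $\Q$ that has discrete series and satisfies the Hasse principle. We prove that the Hecke algebra of its middle-degree completed homology, taken modulo Iwasawa torsion, is unchanged when $G$ is replaced by an inner form differing from it only at $p$ and $\infty$. It is therefore the Hecke algebra of $p$-adic automorphic forms on a definite group. This answers for such groups a question that Serre asked for $\mathrm{GL}_2$. We also prove an exact identity between the mod $p$ characters of $G$ and of the definite group, which is expressed through Kaletha's rigid inner twists. No Shimura variety is needed.
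\end{abstract}

\section{Introduction}

Let $D$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. A cusp form for $\mathrm{GL}_2$ has the Hecke eigenvalues of an automorphic form on $D^\times$ only if its component at $p$ is square-integrable. Serre \cite{Ser96} discovered that this restriction disappears modulo $p$, and asked whether it also disappears $p$-adically. Howe \cite{How22} proved that it does: the two completed Hecke algebras are isomorphic. The same questions can be asked for any group with discrete series. Such a group has an inner form that is compact at $\infty$ and unchanged away from $p$, and the automorphic forms on the latter are the algebraic modular forms of Gross \cite{Gro99}.

The arguments of Serre and Howe use the supersingular locus of the modular curve. Serre's was extended to the mod $p$ coherent cohomology of Siegel varieties by Ghitza \cite{Ghi04}, and to Shimura varieties of Hodge type by Terakado and Yu \cite{TY22}. In another direction, Emerton and Pa\v{s}k\=unas \cite{EP20} and Fintzen and Shin \cite{FS21} showed that supercuspidal points are dense in Hecke algebras of definite groups, which allows a classical correspondence to be interpolated where one is available. The split groups $G_2$, $F_4$ and $E_8$ have neither a Shimura variety nor a full classical correspondence, and we know of no earlier result of this kind for them. In this paper we treat semisimple groups of all types by one method.

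Throughout, $G$ is a connected semisimple $\Q$-group such that $G_\R$ has an anisotropic maximal torus and $\ker^1(\Q,G)=1$. Both conditions pass to inner forms. The second holds if $G$ is simply connected, adjoint, or the restriction of scalars of an absolutely almost simple group \cite{San81}. Let $X$ be the symmetric space of $G(\R)$, of dimension $2q$. Let $d(G)$ be the size of a discrete series $L$-packet of $G(\R)$, and $\nu_G$ the Euler--Poincar\'e measure on $G(\Q_p)$. Fix a tame level $K^p$, and put
\[ X_K=G(\Q)\backslash X\times G(\A_f)/K^pK,\qquad \widetilde H_i(G)=\varprojlim_K H_i(X_K,\Z_p), \]
where $K$ runs over the compact open subgroups of $G(\Q_p)$. For a uniform pro-$p$ subgroup $K_0$, the completed homology $\widetilde H_i(G)$ is a finitely generated module over the Noetherian domain $\Lambda=\Z_p[[K_0]]$. It is a torsion module unless $i=q$ \cite{CE12}. Let $\T$ be the spherical Hecke algebra over $\Z_p$ away from a finite set of primes, containing $p$, outside which $K^p$ is hyperspecial. Its profinite completion $\widehat\T$ acts on $\widetilde H_q(G)$. We write $\T(G)$ for the image of $\widehat\T$ in the endomorphisms of $\widetilde H_q(G)$ modulo its $\Lambda$-torsion.

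Call an inner twist $G'$ of $G$ a \emph{$(p,\infty)$-form} if it is trivial over $\Q_\ell$ for every prime $\ell\ne p$. We then fix an isomorphism $G(\A_f^p)\cong G'(\A_f^p)$ that differs from the twisting by inner automorphisms, and use it to transport $K^p$ and $\T$.

\begin{thm}\label{thm:A}
For each $t\in\widehat\T$, the number
\[ d(G)^{-1}\cdot|\nu_G(K_0)|\cdot\rk_\Lambda\bigl(t\widetilde H_q(G)\bigr) \]
is unchanged when $G$ is replaced by a $(p,\infty)$-form $G'$. Consequently there is an isomorphism $\T(G)\cong\T(G')$ matching the Hecke operators.
\end{thm}

Every $G$ has a $(p,\infty)$-form $I$ with $I(\R)$ compact. Then $\widetilde H_0(I)$ is free over the Iwasawa algebra, and $\T(I)$ is the usual Hecke algebra of continuous $p$-adic functions on $I(\Q)\backslash I(\A_f)/K^p$. For $G$ itself nothing is lost by dividing out the torsion at a maximal ideal where the mod $p$ homology of $X_{K_0}$ is concentrated in degree $q$, because the localized completed homology is then free. In general we make no assertion about the torsion, and we do not treat groups with center of positive dimension.

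Theorem \ref{thm:A} ignores the action of $G(\Q_p)$. To include it one must decide which conjugacy classes of $I(\Q_p)$ belong to a given class of $G(\Q_p)$, and stable conjugacy is too coarse for this. One needs an invariant measuring the relative position of elements in two different inner forms. When $G$ is simply connected, neither Galois cocycles nor isocrystals supply it. Kaletha \cite{Kal16} supplied it, for the purpose of parameterizing $L$-packets, by replacing the Galois group with a canonical gerb. For an anisotropic maximal torus $T$ his invariants form a quotient of $X_*(T_{\rm ad})$, \emph{both at $p$ and at $\infty$}. This is the feature we exploit. A conjugacy class $\mu$ of cocharacters of $I_{\rm ad}$ defines a real form, the class $-\mu$ defines a $p$-adic form, and together they define a $(p,\infty)$-form $G$ of $I$. Every $G$ arises in this way. If $s\in G(\Q_p)$ lies in an anisotropic maximal torus $T$ and has connected centralizer, each member $\lambda$ of the Weyl orbit $\Omega_T\subset X_*(T_{\rm ad})$ given by $\mu$ singles out a conjugacy class $s^\lambda$ in $I(\Q_p)$. These constructions are in Section \ref{sec:mu}.

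Suppose in addition that $s$ has finite order prime to $p$, and let $J$ be its centralizer. For a system of eigenvalues $\m:\T\to\overline\F_p$ and an open pro-$p$ subgroup $U$ normalized by $s$, put
\[ \Theta^G_\m(s)=\nu_J(U\cap J(\Q_p))\sum_i(-1)^i\Br\bigl(s\mid H_i(X_U,\overline\F_p)_\m\bigr), \]
where $\Br$ is the Brauer character. We will see that this is independent of $U$.

\begin{thm}\label{thm:B}
Let $G$ be obtained from $(I,\mu)$, and assume that the projection of $K^p$ to some $G(\Q_\ell)$ is torsion-free. Then for all $\m$ and $s$ as above
\[ \Theta^G_\m(s)=\frac{d(G)}{|\Omega_T|}\sum_{\lambda\in\Omega_T}\Theta^I_\m(s^\lambda). \]
In particular, $\m$ occurs in the mod $p$ automorphic forms on $I$ of tame level $K^p$ if and only if $\sum_i(-1)^i\dim H_i(X_U,\overline\F_p)_\m\ne0$ for one, equivalently every, open pro-$p$ subgroup $U\subset G(\Q_p)$.
\end{thm}

The last sentence is the analogue of Serre's mod $p$ theorem. The identity itself holds for endoscopic $\m$ as well. Relations of this type for division algebras appear in the work of Gee--Geraghty \cite{GG15} and Dotto \cite{Dot} on the Breuil--M\'ezard conjecture.

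Both theorems come from one comparison of Lefschetz numbers, Theorem \ref{thm:comp}, and several of its ingredients are borrowed. Comparing inner forms through Euler--Poincar\'e functions is Kottwitz's method \cite{Kot88}, and the stable half of Theorem \ref{thm:comp} could also be extracted from his stabilization. The other half cannot be stated without the rigid invariants. The sum over $\Omega_T$ has the shape of the operator that Hansen, Kaletha and Weinstein \cite{HKW22} obtain from local shtukas. Here it comes instead from the real place. For split and compact $G_2$ in level one, a comparison over $\C$ was made by Dalal \cite{Dal21}. Computing Iwasawa ranks as limits is due to Harris \cite{Har79}, and was applied to completed homology by Calegari and Emerton \cite{CE12}.

In Section \ref{sec:rig} we recall rigid inner twists and use them to list the rational conjugacy classes of all $(p,\infty)$-forms at once. Section \ref{sec:lef} compares Lefschetz numbers. In Section \ref{sec:app} we deduce the two theorems and give examples.

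\section{Some notation}

Let $\Gamma=\mathrm{Gal}(\overline\Q/\Q)$. For each place $v$ we use the embedding $\overline\Q\to\overline\Q_v$ that enters the construction of the global gerb in \cite{Kal18}. Let $\Gamma_v$ be the decomposition group, and let $\mathfrak a$ and $\mathfrak a_v$ be the augmentation ideals of $\Gamma$ and $\Gamma_v$. The letter $\ell$ always denotes a prime different from $p$. We fix an isomorphism $\overline\Q_p\cong\C$.

Let $Z$ be the center of $G$. For a connected reductive subgroup $J\subset G$ of maximal rank, with maximal torus $T$ and coroot lattice $Q_J^\vee$, put $Y=X_*(T)$, $\bar Y=X_*(T/Z)$, and
\[ A_v(J)=\bar Y/(\mathfrak a_vY+Q_J^\vee),\qquad A(J)=\bar Y/(\mathfrak aY+Q_J^\vee). \]
These groups do not depend on $T$ \cite[Lemma 4.2]{Kal16}, and they are unchanged by inner twisting.

A semisimple element is \emph{good} if its centralizer is connected. It is \emph{elliptic at $v$} if it lies in a maximal torus that is anisotropic over $\Q_v$. We write $e(J)$ for the Kottwitz sign \cite{Kot83} and $\tau(J)$ for the Tamagawa number. If a real group $J$ has an anisotropic maximal torus $T$, then $2q(J)$ is the dimension of its symmetric space and $d(J)=|\ker(H^1(\R,T)\to H^1(\R,J))|$. Haar measures on inner forms are always chosen compatibly.

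\section{Conjugacy classes in rigid inner twists}\label{sec:rig}

\subsection{The local and global gerbs}

Kaletha constructs an extension $W_v$ of $\Gamma_v$ by a profinite multiplicative group $u_v$. We write $Z^1(W_v,J)$ for the continuous cocycles $W_v\to J(\overline\Q_v)$ whose restriction to $u_v$ is an algebraic homomorphism to $Z$, and $H^1(W_v,J)$ for their classes. The classes trivial on $u_v$ form $H^1(\Q_v,J)$. A cocycle $c$ defines an inner form $J_c$, and $y\mapsto yc$ is a bijection $H^1(W_v,J_c)\to H^1(W_v,J)$. We need two results.
\begin{enumerate}
\item[(L1)] There is a functorial map $\kappa_v:H^1(W_v,J)\to A_v(J)$ extending Kottwitz's map. If $v$ is finite or $J$ is a torus, it is a bijection onto the torsion subgroup \cite[Theorems 4.8, 4.11, Proposition 5.3]{Kal16}.
\item[(L2)] If $T\subset J$ is a fundamental maximal torus, for instance an anisotropic one, then $H^1(W_v,T)\to H^1(W_v,J)$ is surjective \cite[Corollary 3.7]{Kal16}.
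\end{enumerate}
When $\kappa_v$ is injective we use it as an identification. By (L2), both $c$ and $y$ above can be moved into one fundamental torus. Therefore
\begin{equation}\label{eq:add}
\kappa_v(yc)=\kappa_v(y)+\kappa_v(c).
\end{equation}

Globally there is an extension $\E$ of $\Gamma$ by a profinite multiplicative group $P$. There are sets $H^1(\E,J)$, defined in the same way, and functorial localization maps $x\mapsto x_v\in H^1(W_v,J)$. The following is proved in \cite[\S3]{Kal18}. Sums of the $\kappa_v$ are taken in $A(J)$.
\begin{enumerate}
\item[(G1)] The map $H^1(\E,G)\to H^1(\Q,G_{\rm ad})$ is surjective.
\item[(G2)] At almost all places a given cocycle localizes to an unramified Galois cocycle with integral values.
\item[(G3)] We have $\sum_v\kappa_v(x_v)=0$ for $x\in H^1(\E,J)$. If $J$ is a torus, every finitely supported family of local classes with sum zero comes from $H^1(\E,J)$.
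\item[(G4)] The restriction of $x$ to $P$ is determined by the restrictions of the $x_v$ to the $u_v$.
\end{enumerate}
Two classes in $H^1(\E,G)$ with the same localizations are equal. Indeed, by (G4) they differ by a locally trivial Galois class in an inner form of $G$, and $\ker^1$ vanishes.

Let $z\in Z^1(\E,G)$, and let $\gamma\in G(\Q)$ be good, with centralizer $J$. If $\delta=g\gamma g^{-1}$ lies in $G_z(\Q)$, where $g\in G(\overline\Q)$, then $w\mapsto g^{-1}z(w)w(g)$ is a cocycle in $J$. We call its class the \emph{invariant} of $\delta$ relative to $\gamma$. As in \cite[\S5.1]{Kal16}, we obtain the following by direct verification.

\begin{fct}\label{fct:inv}
The invariant is a bijection from the $G_z(\Q)$-classes that are geometrically conjugate to $\gamma$ onto the fiber of $H^1(\E,J)\to H^1(\E,G)$ over $z$. The same holds over each $\Q_v$, compatibly with localization.
\end{fct}

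We denote the local fiber by $\mathcal X_v$, and the class with invariant $x$ by $\gamma_x$. Its centralizer is $J_x$. For $z=1$ the local fiber is $\mathcal D_v=\ker(H^1(\Q_v,J)\to H^1(\Q_v,G))$.

\subsection{Rational classes}

Let $G'$ be a $(p,\infty)$-form of $G$. By (G1) we may write $G'=G_z$. The chosen isomorphism $G\to G'$ over $\Q_\ell$ is $\Ad(g_\ell)$ for some $g_\ell\in G(\overline\Q_\ell)$, and the cocycle
\[ \zeta_\ell(w)=g_\ell^{-1}z_\ell(w)w(g_\ell) \]
takes values in $Z$. The isomorphism identifies the class $\gamma_y$ of $G(\Q_\ell)$, for $y\in\mathcal D_\ell$, with the class $\gamma_{\zeta_\ell y}$ of $G'(\Q_\ell)$, and $\mathcal X_\ell=\zeta_\ell\mathcal D_\ell$. By (G2) almost all $\zeta_\ell$ are unramified. By Lang's theorem, almost all of them then become trivial in any given maximal $\Q$-torus.

\begin{pro}\label{pro:rat}
Let $\gamma\in G(\Q)$ be good and elliptic at $p$ and $\infty$. Then $\gamma$ is geometrically conjugate to an element of $G'(\Q)$. A family $(x_v)\in\prod_v\mathcal X_v$ comes from a class in $G'(\Q)$ if and only if almost all $x_v$ are trivial and $\sum_v\kappa_v(x_v)=0$. In that case it comes from exactly $|\ker^1(\Q,J)|$ classes.
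\end{pro}

\begin{proof}
By weak approximation \cite[\S7.1]{PR94}, choose a maximal $\Q$-torus $T\subset J$ that is anisotropic at $p$ and $\infty$. Let $c_\ell\in H^1(W_\ell,T)$ be the class of $\zeta_\ell$. By (L2), choose $c_p$ and $c_\infty$ lying over $z_p$ and $z_\infty$. The element $\sum_v\kappa_v(c_v)$ of $A(T)$ dies in $A(G)$ by (G3), so it is the class of an element of $Q_G^\vee$. Subtract this element from $c_p\in A_p(T)$. This makes the sum zero and does not change the image of $c_p$ in $H^1(W_p,G)=A_p(G)$. By (G3) the family now comes from some $c\in Z^1(\E,T)$. The image of $c$ in $H^1(\E,G)$ has the same localizations as $z$, so it equals $z$. This proves the first assertion.

For the same reason, the global fiber in Fact \ref{fct:inv} consists of all $x\in H^1(\E,J)$ with $x_v\in\mathcal X_v$ for every $v$. By (G4) these have the form $yc$ with $y\in H^1(\Q,J_c)$. Likewise each element of $\mathcal X_v$ has the form $y_vc_v$ with $y_v\in H^1(\Q_v,J_c)$. By \eqref{eq:add}, $\sum\kappa_v(y_vc_v)=\sum\kappa_v(y_v)$. A finitely supported family $(y_v)$ is global exactly when this sum vanishes \cite[Proposition 2.6]{Kot86}. It then has $|\ker^1(\Q,J)|$ preimages, since this number is the same for all inner forms of $J$ \cite[\S4]{Kot84}.
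\end{proof}

\subsection{The twist attached to a cocharacter}\label{sec:mu}

Let $I$ be a group as in the introduction with $I(\R)$ compact, and let $\mu$ be a conjugacy class of cocharacters of $I_{\rm ad}$ over $\overline\Q$. For a maximal torus $T$ of $I$ or of an inner twist, let $\Omega_T\subset\bar Y$ be the corresponding Weyl orbit. If $T$ is anisotropic over $\Q_v$, then $H^1(W_v,T)=\bar Y/\mathfrak a_vY$ by (L1). So each $\lambda\in\Omega_T$ defines a class in $H^1(W_v,T)$.

\begin{lem}\label{lem:mu}
\begin{enumerate}
\item Let $v\in\{p,\infty\}$, and let $T\subset I$ be anisotropic over $\Q_v$. All $\lambda\in\Omega_T$ have the same image $[\mu]_v\in H^1(W_v,I)$, which does not depend on $T$. The set $\Omega_T$ maps onto the fiber of $H^1(W_\infty,T)\to H^1(W_\infty,I)$ over $[\mu]_\infty$, and all points of that fiber have equally many preimages.
\item There is a unique $z\in H^1(\E,I)$ with $z_\infty=[\mu]_\infty$, $z_p=-[\mu]_p$, and all $z_\ell$ trivial.
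\item Every $G$ has the form $I_z$ for some $(I,\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
At $p$, the first statement holds because the Weyl group acts trivially on $A_p(I)$. At $\infty$, all maximal tori of $I$ are $I(\R)$-conjugate, and every Weyl element has a representative in $I(\R)$. So $[\mu]_\infty$ is well defined. Let $x\in Z^1(W_\infty,T)$. The fiber through $x$ classifies embeddings of $T$ into $I_x$, and the anisotropic maximal tori of $I_x$ are conjugate under $I_x(\R)$. Hence the fiber consists of the classes $n^{-1}x(w)w(n)$ with $n$ normalizing $T$. Taking $n$ real shows that it is a single Weyl orbit. This proves (1).

For (2), choose a maximal $\Q$-torus $T$ anisotropic at $p$, and $\lambda\in\Omega_T$. Apply (G3) to the family that is $\lambda$ at $\infty$, $-\lambda$ at $p$, and trivial elsewhere. Uniqueness was noted after (G4).

For (3), choose $T\subset G$ anisotropic at $p$ and $\infty$. The compact form of $G_\R$ is an inner twist. By (L2) it is given by some $-\lambda\in\bar Y$. Let $c\in Z^1(\E,T)$ be $-\lambda$ at $\infty$, $\lambda$ at $p$, and trivial elsewhere. Take $I=G_c$, let $\mu$ be the class of $\lambda$, and take $z=c^{-1}$.
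\end{proof}

We say that $G=I_z$ is \emph{obtained from $(I,\mu)$}. In this case we identify $I(\A_f^p)$ with $G(\A_f^p)$ by elements $g_\ell$ for which $\zeta_\ell=1$. They can be taken integral for almost all $\ell$, by (G2) and Lang's theorem.

Let $\gamma\in I(\Q_p)$ be good and elliptic, and let $T$ be an anisotropic maximal torus of its centralizer $J$. For $\lambda\in\Omega_T$, the image of $-\lambda$ in $H^1(W_p,J)=A_p(J)$ lies over $z_p$. We write $\gamma^{-\lambda}$ for the class in $G(\Q_p)$ with this invariant. Symmetrically, $I$ is the twist of $G$ by $z^{-1}$, so a good elliptic $\delta\in G(\Q_p)$ gives classes $\delta^\lambda$ in $I(\Q_p)$.

The multiset of these classes does not depend on $T$, because conjugation in $J$ acts trivially on $A_p(J)$. If $\delta$ is a good elliptic element of either group and $\delta_x$ is a class in either group, then, as multisets indexed by the Weyl orbit,
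\begin{equation}\label{eq:shift}
\{(\delta_x)^{\pm\lambda}\}=\{\delta_{x\pm\lambda}\}.
\end{equation}
The sign is $+$ if $\delta_x$ lies in $G$ and $-$ if it lies in $I$. To see this, lift $x$ to $T$ by (L2). Then $\delta_x$ is the image of $\delta$ under a rational embedding of $T$, and invariants of successive embeddings add in the abelian group $H^1(W_p,T)$.

\section{Comparison of Lefschetz numbers}\label{sec:lef}

\subsection{The Lefschetz formula}

For a locally constant compactly supported measure $f$ on $G(\A_f)$, let $L(f)$ be the alternating sum of the traces of $f$ on the complex cohomology of $G(\Q)\backslash X\times G(\A_f)$ at any sufficiently small level. We let Hecke operators act on homology by transposition, so that the traces are the same.

Let $J$ be a connected reductive group with anisotropic center over $\Q_p$. The Euler--Poincar\'e measure $\nu_J$ on $J(\Q_p)$ has sign $(-1)^{\rk_{\Q_p}J}$, and the absolute values $|\nu_J|$ are compatible among inner forms \cite[Theorem 1]{Kot88}. If $J_\R$ has an anisotropic maximal torus, the Euler--Poincar\'e measure $\nu_{J,\infty}$ on $J(\R)$ is $(-1)^{q(J)}d(J)$ times the measure compatible with the probability measure on the compact inner form \cite{Ser71}.

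\begin{fct}[{\cite[Theorem 2]{Kot88}}]\label{fct:ep}
There is a measure $f_{\rm EP}\,dg$ on $G(\Q_p)$, with $f_{\rm EP}$ a finite sum of locally constant functions supported on compact open subgroups, that has the following property. Its orbital integral at a semisimple $\delta$, taken with respect to a measure $dj$ on the connected centralizer $J$, is $\nu_J/dj$ if $\delta$ is elliptic and zero otherwise. In particular $f_{\rm EP}(1)\,dg=\nu_G$.
\end{fct}

\begin{fct}\label{fct:lef}
Let $f=f_p\otimes h$, where the orbital integrals of $f_p$ vanish at all non-elliptic regular semisimple elements. Then
\[ L(f)=\sum_\delta[G_\delta(\Q):J(\Q)]^{-1}\,\tau(J)\,\frac{\nu_{J,\infty}}{dj_\infty}\,O_\delta(f). \]
The sum is over the semisimple classes of $G(\Q)$ that are elliptic at $\infty$. Here $J$ is the identity component of the centralizer $G_\delta$, and $\prod dj_v$ is its Tamagawa measure.
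\end{fct}

This is the term $M=G$ in the Lefschetz formula of Goresky, Kottwitz and MacPherson for ordinary cohomology \cite[\S\S7.14, 7.17]{GKM97}; see also \cite{Fra98}. The remaining terms are combinations of orbital integrals of the constant terms $f_M$ for proper Levi subgroups $M$. These vanish, because all regular orbital integrals of $(f_p)_M$ do.

Call a function $F$ on $G(\Q_p)$ \emph{good} if it is locally constant, invariant under conjugation, and zero at all semisimple elements that are not good. For a test measure $h$ on $G(\A_f^p)$ put $L_G(F,h)=L(Ff_{\rm EP}\,dg\otimes h)$. The two facts give
\begin{equation}\label{eq:L}
L_G(F,h)=\sum_\delta\tau(J)\,\frac{\nu_{J,\infty}}{dj_\infty}\,\frac{\nu_J}{dj_p}\,F(\delta)\,O_\delta(h).
\end{equation}
This is a finite sum over the good classes of $G(\Q)$ that are elliptic at $p$ and $\infty$.

\subsection{The comparison}

\begin{thm}\label{thm:comp}
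\begin{enumerate}
\item Let $G'$ be a $(p,\infty)$-form of $G$. Let $F$ and $F'$ be good functions on $G(\Q_p)$ and $G'(\Q_p)$ that agree on all geometrically conjugate pairs of elliptic elements. Then
\[ d(G)^{-1}L_G(F,h)=d(G')^{-1}L_{G'}(F',h). \]
\item Let $G$ be obtained from $(I,\mu)$. Let $F$ and $F^I$ be good functions on $G(\Q_p)$ and $I(\Q_p)$ such that $F^I(\gamma)=|\Omega_T|^{-1}\sum_{\lambda\in\Omega_T}F(\gamma^{-\lambda})$ for all good elliptic $\gamma$. Then
\[ L_G(F,h)=d(G)\,L_I(F^I,h). \]
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $h=\bigotimes h_\ell$. We first treat an arbitrary $(p,\infty)$-form $G'=G_z$ and an arbitrary good $F'$. By Proposition \ref{pro:rat}, applied to $z$ and to $z^{-1}$, the sums \eqref{eq:L} for $G$ and $G'$ involve the same geometric conjugacy classes. Fix one of them, with representative $\gamma\in G(\Q)$ and centralizer $J$. Fix a maximal $\Q$-torus $T\subset J$ that is anisotropic at $p$ and $\infty$.

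Consider a class in $G'(\Q)$ with invariant $x$. We have $\tau(J_x)=\tau(J)$ by \cite{Kot88}. The signs of $\nu_{J_x,\infty}$ and $\nu_{J_x}$ are $e(J_{x_\infty})$ and $e(J_{x_p})$ times the corresponding signs for the quasi-split inner form of $J$. By the product formula \cite{Kot83}, $e(J_{x_\infty})e(J_{x_p})=\prod_\ell e(J_{x_\ell})$. For a family $y=(y_\ell)$, with $y_\ell\in\mathcal D_\ell$ almost always trivial, put
\[ O_y=\prod_\ell e(J_{y_\ell})\,O_{\gamma_{y_\ell}}(h_\ell). \]
By Proposition \ref{pro:rat}, the geometric class of $\gamma$ contributes to $L_{G'}(F',h)$ the amount
\begin{equation}\label{eq:star}
C(\gamma)\sum_yO_y\sum_{x_\infty\in\mathcal X_\infty}d(J_{x_\infty})\sum_{x_p}F'(\gamma_{x_p}).
\end{equation}
The innermost sum runs over those $x_p\in\mathcal X_p$ for which
\begin{equation}\label{eq:cond}
\kappa_p(x_p)+\kappa_\infty(x_\infty)+\sum_\ell\kappa_\ell(\zeta_\ell y_\ell)=0\quad\text{in }A(J).
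\end{equation}
The constant $C(\gamma)$ collects $\tau(J)$, $|\ker^1(\Q,J)|$, the two quasi-split signs, $|\nu_J|/dj_p$, and the inverse volume of the compact real form of $J$. It does not depend on $z$.

By (L2) and twisting, $d(J_{x_\infty})$ is the number of preimages of $x_\infty$ in $H^1(W_\infty,T)$. Hence the weighted sum over $\mathcal X_\infty$ in \eqref{eq:star} is the unweighted sum over the fiber $\mathcal Y$ of $H^1(W_\infty,T)\to H^1(W_\infty,G)$ above $z_\infty$. This fiber has $d(G')$ elements.

We prove (1). Here $F'(\gamma_{x_p})=F(\gamma)$ for all $x_p$. The group $\mathcal D_p$ is the image of $Q_G^\vee$ in $A_p(J)$, and $\mathcal X_p$ is a coset of it. The group $\mathcal D_p$ maps onto the image $\mathfrak K$ of $Q_G^\vee$ in $A(J)$, which is the kernel of $A(J)\to A(G)$. Since $\sum_v\kappa_v(z_v)=0$, condition \eqref{eq:cond} always has a solution $x_p$. It therefore has exactly $|\mathcal D_p|/|\mathfrak K|$ solutions. So \eqref{eq:star} equals
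\[ d(G')\cdot C(\gamma)\,F(\gamma)\,\frac{|\mathcal D_p|}{|\mathfrak K|}\sum_yO_y. \]
The same computation applies to $z=1$, and (1) follows.

We prove (2). Now the base group is $I$, its twist is $G$, and all $\zeta_\ell$ are trivial. By Lemma \ref{lem:mu}(1), the sum over $\mathcal Y$ is $d(G)/|\Omega_T|$ times the sum over $\lambda\in\Omega_T$, where $x_\infty$ is the image of $\lambda$. For each $\lambda$ write $x_p=y_p-\lambda$ with $y_p\in\mathcal D_p$. The classes defined by $\lambda$ at $p$ and at $\infty$ have the same image in $A(J)$, so they cancel in \eqref{eq:cond}. What remains is the condition $\kappa_p(y_p)+\sum_\ell\kappa_\ell(y_\ell)=0$, which does not involve $\lambda$. Thus \eqref{eq:star} equals
\[ d(G)\,C(\gamma)\sum_yO_y\sum_{y_p}\frac1{|\Omega_T|}\sum_{\lambda\in\Omega_T}F(\gamma_{y_p-\lambda}), \]
with $y_p$ subject to that condition. By \eqref{eq:shift} the last average is $F^I(\gamma_{y_p})$. For the trivial twist of $I$, the fiber $\mathcal Y$ is the trivial class alone. So the expression is $d(G)$ times the contribution of $\gamma$ to $L_I(F^I,h)$.
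\end{proof}

\section{Applications to $p$-adic automorphic forms}\label{sec:app}

\subsection{Completed homology}

Give $G(\A_f)$ the discrete topology, and let $C$ be the singular chain complex of $G(\Q)\backslash X\times G(\A_f)/K^p$. It carries commuting actions of $G(\Q_p)$ and of the Hecke operators away from $p$. Let $K\subset G(\Q_p)$ be compact open, and suppose that the arithmetic groups of level $K^pK$ are torsion-free. Then $C$ is a complex of free $\Z[K]$-modules. By Borel--Serre it is homotopy equivalent to a bounded complex of finite free ones.

Choose a Lie lattice $\mathfrak l\subset\g=\mathrm{Lie}\,G(\Q_p)$ so small that $K_n=\exp(p^n\mathfrak l)$ is uniform for all $n\ge0$. Taking $K=K_0$ and extending scalars, we obtain a bounded complex $C_\Lambda$ of finite free $\Lambda$-modules with homology $\widetilde H_*(G)$. Its ring of endomorphisms up to homotopy is profinite, so $\widehat\T$ maps to it. For a representation $N$ of a finite quotient of $K_0$, write $H_i(N)=H_i(C_\Lambda\otimes_\Lambda N)$. The product $|\nu_G(K_0)|\rk_\Lambda(\cdot)$ does not depend on $K_0$, so this choice of $K_0$ is harmless.

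\begin{lem}\label{lem:app}
Let $N_n$ be a direct summand of $\overline\Q_p[K_0/K_n]$, with $\dim N_n\ge\epsilon[K_0:K_n]$ for a fixed $\epsilon>0$. Then for $t\in\widehat\T$
\[ \lim_{n\to\infty}\frac{\dim tH_i(N_n)}{\dim N_n}=\rk_\Lambda\bigl(t\widetilde H_i(G)\bigr). \]
\end{lem}

\begin{proof}
By Harris's theorem \cite{Har79}, see also \cite{BLLS14}, a nonzero $a\in\Lambda$ has kernel of dimension $o([K_0:K_n])$ on $\Q_p[K_0/K_n]$. So its kernel on $N_n$ has dimension $o(\dim N_n)$. The ring $\Lambda$ is an Ore domain. Any matrix over it can therefore be made diagonal by elementary operations and by multiplying rows and columns by nonzero elements. Each such step changes its rank on $N_n$ by $o(\dim N_n)$. Hence that rank, divided by $\dim N_n$, tends to its rank over the skew field of fractions of $\Lambda$.

Represent $t$ by a chain map. Over $N_n$, as over the skew field, the rank of $t$ on $H_i$ equals
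\[ \rk\begin{pmatrix}\partial_i&0\\ t&\partial_{i+1}\end{pmatrix}-\rk\partial_i-\rk\partial_{i+1}. \]
The skew field is flat over $\Lambda$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:ss}
The space $H_i(X_{K_n},\Q_p)$ has a $\T$-stable subspace $B_n$ of dimension $o([K_0:K_n])$ such that $\T$ acts semisimply on the quotient.
\end{lem}

\begin{proof}
Let $B_n$ be the image of the homology of the Borel--Serre boundary. The quotient is dual to the inner cohomology. Over $\C$, the latter is a subquotient of the space of square-integrable harmonic forms, on which the Hecke operators are commuting normal operators. This gives semisimplicity.

Let $\Delta$ be the fundamental group of a component of $X_{K_0}$, and let $\Delta_n$ be the kernel of $\Delta\to K_0/K_n$. The $\Delta_n$ have trivial intersection. Let $R$ run over the finitely many $\Delta$-classes of proper parabolic $\Q$-subgroups. The spectral sequence of the Tits building bounds the boundary homology above this component, divided by $[K_0:K_n]$, by
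\[ \sum_R\frac{\dim H_*(\Delta_n\cap R,\Q)}{[\Delta\cap R:\Delta_n\cap R]}. \]
By L\"uck's approximation theorem each term tends to the sum of the $L^2$-Betti numbers of $\Delta\cap R$. These vanish, because $\Delta\cap R$ has an infinite nilpotent normal subgroup \cite[Theorems 13.3, 7.2]{Luc02}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Fix a faithful representation of $G_{\overline\Q}$, and use it for all inner forms. Let $\g_+\subset\g$ be the set of elements whose eigenvalues all have absolute value less than $|p|$. The exponential is an equivariant homeomorphism of $\g_+$ onto an open and closed subset of $G(\Q_p)$. The elements $x$ and $\exp x$ have the same centralizer, which is connected when $x$ is semisimple. So the characteristic function $F_n$ of $\exp(p^n\g_+)$ is good. Together with its analogue on $G'$, it satisfies the hypothesis of Theorem \ref{thm:comp}(1).

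We replace $F_nf_{\rm EP}$ by a function with small support. Let $\phi$ equal $f_{\rm EP}\circ\exp$ on $\g_+$ and zero elsewhere on $\g$. It is locally constant with compact support. Put
\[ f_n(\exp x)=\phi(p^{-n}x)\qquad(x\in\g_+), \]
and let $f_n$ vanish off $\exp\g_+$. Since $x$ and $p^{-n}x$ have the same centralizer, Fact \ref{fct:ep} shows that $f_n$ and $F_nf_{\rm EP}$ have the same semisimple orbital integrals. By Fact \ref{fct:lef},
\begin{equation}\label{eq:fn}
L(f_n\,dg\otimes h)=L_G(F_n,h).
\end{equation}

Choose $c$ such that $\phi$ is supported in $p^{-c}\mathfrak l$ and invariant under $p^c\mathfrak l$, and such that the same holds for $G'$. For large $n$, the function $f_n$ is then a function on the group $K_{n-c}/K_{n+c}$. This group is abelian, and its order does not depend on $n$. For a character $\chi$ of it put $\widehat f_n(\chi)=\int f_n\chi\,dg$. Then
\begin{equation}\label{eq:four}
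\sum_\chi\widehat f_n(\chi)=\vol(K_{n-c})\,\phi(0),\qquad|\widehat f_n(\chi)|\le\vol(K_{n-c})\max|\phi|.
\end{equation}

Fix $t\in\widehat\T$. On the rational $p$-adic homology at level $K_{n+c}$ of $G$ and $G'$ together, $t$ acts as an element of $\T$, because the image of $\T$ is a finite $\Z_p$-module. So there is $h_n\in\T\otimes\Q_p$ that acts on both as the projector onto the part where $t$ is invertible, along the generalized kernel of $t$.

The $\chi$-eigenspace of $H_i(X_{K_{n+c}},\overline\Q_p)$ is $H_i(N_\chi)$, where $N_\chi$ is a direct summand of $\overline\Q_p[K_0/K_{n+c}]$ of dimension $[K_0:K_{n-c}]$. By Lemma \ref{lem:ss}, $t$ maps its generalized kernel into $B_{n+c}$. Hence the dimensions of $h_nH_i(N_\chi)$ and $tH_i(N_\chi)$ differ by $o([K_0:K_{n-c}])$. Lemma \ref{lem:app} applies to every sequence of characters $\chi$. It gives, uniformly in $\chi$,
\[ \dim h_nH_i(N_\chi)=\bigl(\rk_\Lambda t\widetilde H_i(G)+o(1)\bigr)[K_0:K_{n-c}]. \]
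The rank is zero for $i\ne q$. Combining this with \eqref{eq:fn}, \eqref{eq:four} and $\phi(0)\,dg=\nu_G$, we find
\begin{align*}
L_G(F_n,h_n)&=\sum_\chi\widehat f_n(\chi)\sum_i(-1)^i\dim h_nH_i(N_\chi)\\
&\longrightarrow(-1)^q\,\nu_G(K_0)\,\rk_\Lambda\bigl(t\widetilde H_q(G)\bigr).
\end{align*}
The same holds for $G'$, with the same $h_n$. Theorem \ref{thm:comp}(1) now gives the first assertion.

Finally, $t$ kills $\widetilde H_q(G)$ modulo torsion exactly when $t\widetilde H_q(G)$ has rank zero. So the maps from $\widehat\T$ onto $\T(G)$ and $\T(G')$ have the same kernel. \qed

\subsection{Proof of Theorem \ref{thm:B}}

By the hypothesis on $K^p$, all the arithmetic groups that occur are torsion-free. For a test measure $f$ on $G(\Q_p)$, let $L_\m(f)$ be the alternating trace of $f$ on the generalized eigenspaces of $\T$ in $H_*(X_K,\overline\Q_p)$ whose eigenvalues reduce to $\m$, for $K$ sufficiently small. For any $s\in G(\Q_p)$ of finite order prime to $p$, and an open pro-$p$ subgroup $U$ normalized by $s$, put
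\[ \theta_U(s)=\vol(U_s)\sum_i(-1)^i\Br\bigl(s\mid H_i(X_U,\overline\F_p)_\m\bigr). \]
Here and below a subscript $s$ denotes the centralizer, and we fix a Haar measure on $G_s(\Q_p)$.

\begin{lem}\label{lem:br}
The number $\theta(s)=\theta_U(s)$ does not depend on $U$. If $f$ is supported on a compact open subgroup, then $L_\m(f)=\sum_s\theta(s)O_s(f)$. The sum is over the conjugacy classes of elements of finite order prime to $p$.
\end{lem}

\begin{proof}
Let $f$ be supported on $K$ and bi-invariant under an open normal pro-$p$ subgroup $U\subset K$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\Q_p$. The complex $C\otimes_{\Z[K]}\mathcal O[K/U]$ is perfect over $\mathcal O[K/U]$. The algebra $\T\otimes\mathcal O$ acts on it up to homotopy, through a finite $\mathcal O$-algebra. Its localization at $\m$ is thus a direct summand, and is again perfect.

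The alternating character of this localization is therefore a virtual projective character of $K/U$. It vanishes on $p$-singular elements. On $p$-regular elements it is the alternating Brauer character of the mod $p$ homology. By the Schur--Zassenhaus theorem, the $p$-regular classes of $K/U$ correspond to the $K$-classes of elements $s\in K$ of order prime to $p$, and the centralizer of $s$ in $K/U$ is $K_s/U_s$. Summing over these classes gives
\begin{equation}\label{eq:br}
L_\m(f)=\sum_s\theta_U(s)\int_{K_s\backslash K}f(k^{-1}sk).
\end{equation}

Now take $K=U\langle s\rangle$, and let $f$ be the probability measure on $sU$. Apply \eqref{eq:br} with $U$, and again with a smaller open normal subgroup $U'$. Only the class of $s$ contributes, so $\theta_U(s)=\theta_{U'}(s)$. Any two choices of $U$ can be compared in this way through smaller ones. Hence $\theta$ is well defined, and it is invariant under conjugation by $G(\Q_p)$. Grouping the $K$-classes in \eqref{eq:br} into $G(\Q_p)$-classes gives the lemma.
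\end{proof}

Let $s$ be as in the theorem, with centralizer $J$. Every compact element of $G(\Q_p)$ is uniquely a commuting product of an element of finite order prime to $p$ and a topologically unipotent element. Let $F_s$ be the characteristic function of the set of compact elements whose first factor is conjugate to $s$ and whose second factor lies in $\exp\g_+$.

This function is locally constant. The centralizer of $s\exp x$ is the centralizer of $x$ in the connected group $J$, and is connected when $x$ is semisimple. So $F_s$ is good. Among the classes of finite order prime to $p$, it is nonzero only at $s$. Lemma \ref{lem:br} and Fact \ref{fct:ep} therefore give
\begin{equation}\label{eq:Fs}
L_\m(F_sf_{\rm EP}\,dg)=\Theta^G_\m(s).
\end{equation}
The same holds for $I$.

Let $\gamma\in I(\Q_p)$ be good and elliptic, with first factor $s'$ geometrically conjugate to $s$. An anisotropic maximal torus containing $\gamma$ also contains $s'$, and the first factor of $\gamma^{-\lambda}$ is $(s')^{-\lambda}$. By \eqref{eq:shift}, the number of $\lambda$ with $(s')^{-\lambda}$ conjugate to $s$ equals the number of $\lambda$ with $s^\lambda$ conjugate to $s'$. Hence the good function
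\[ F^I=|\Omega_T|^{-1}\sum_{\lambda\in\Omega_T}F_{s^\lambda} \]
satisfies the hypothesis of Theorem \ref{thm:comp}(2) for $F=F_s$.

Choose $h\in\T\otimes\overline\Q_p$ that acts as the projector onto the $\m$-part on the finitely many homology groups of $G$ and $I$ involved. Then Theorem \ref{thm:comp}(2) and \eqref{eq:Fs} give the identity of Theorem \ref{thm:B}.

For $s=1$ every $s^\lambda$ is $1$. The identity then reads
\begin{equation}\label{eq:one}
\nu_G(U)\sum_i(-1)^i\dim H_i(X_U,\overline\F_p)_\m=d(G)\,\nu_I(U')\dim H_0(X^I_{U'},\overline\F_p)_\m
\end{equation}
for any open pro-$p$ subgroups $U\subset G(\Q_p)$ and $U'\subset I(\Q_p)$. Here $X^I_{U'}$ is the finite set attached to $I$. Both measures are nonzero, and the last assertion of the theorem follows. \qed

\subsection{Examples}

Let $I=\mathrm{SL}_1(D)$, and let $\mu$ be the class of half a coroot. Then $G=\mathrm{SL}_2$ and $d(G)=2$. Take full tame level and $t=1$. Since $|\nu_G(\mathrm{SL}_2(\Z_p))|=p-1$ and $\chi(\mathrm{SL}_2(\Z))=-1/12$, the number in Theorem \ref{thm:A} is $(p-1)/24$. Computed for $I$, it is Eichler's mass, which has the same value.

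For an anisotropic torus $T$ of this group we have $H^1(W_p,T)=\Z/4\Z$, and the two members of $\Omega_T$ give the classes $\pm1$. Neither lies in $H^1(\Q_p,T)$. For regular $s$, the elements $s^\lambda$ are the two conjugacy classes of $I(\Q_p)$ that are geometrically conjugate to $s$. Theorem \ref{thm:B} says that $\Theta_\m^G(s)$ is the sum of the values of $\Theta^I_\m$ at these two classes.

Now let $G$ be split of type $G_2$, $F_4$ or $E_8$. The definite form $I$ is isomorphic to $G$ at every finite prime, and $d(G)$ is $3$, $12$ and $135$ respectively. For every $p$ and every tame level, Theorem \ref{thm:A} identifies $\T(G)$ with the completed Hecke algebra of algebraic modular forms on $I$. Under the hypothesis of Theorem \ref{thm:B}, formula \eqref{eq:one} shows that at pro-$p$ level each mod $p$ eigensystem occurs in the Euler characteristic of $G$ exactly $d(G)$ times as often as it occurs on $I$.

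\end{document}
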